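\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diam}{diam}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Dynamical degrees and the Serre problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
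An algebraic automorphism $f$ of a smooth complex affine variety defines a flat bundle over the annulus $1<|w|<e^m$, with Stein base and Stein fiber. We prove that the total space is Stein whenever $m\log\Lambda\le 2\pi^2$, where $\Lambda$ is the larger of the first dynamical degrees of $f$ and $f^{-1}$. We prove the converse for all affine surfaces and, in any dimension, for automorphisms with $\lambda_1>\lambda_2$, for regular automorphisms, and for families of surface automorphisms over a base of slower growth. This solves the Serre problem for these bundles, and shows that $\Lambda$ is invariant under biholomorphic conjugacy between such maps. The converse is obtained by attaching a divisor at infinity to plurisubharmonic functions of arbitrary growth and comparing it with the dynamical degrees.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $X$ be a smooth irreducible complex affine variety of dimension $d$ and let $f$ be an algebraic automorphism of $X$. For $0<m<\infty$, we write
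\[
E_m(f)\longrightarrow A_m=\{w\in\C : 1<|w|<e^m\}
\]
for the flat holomorphic bundle with fiber $X$ and monodromy $f$. Serre \cite{Se} asked whether a holomorphic bundle with Stein base and Stein fiber is Stein. Skoda \cite{Sk} found a counterexample with fiber $\C^2$, and Demailly \cite{De} showed that $E_m(f)$ is already one when $f$ is a suitable H\'enon map of degree $k$ and $m\log k$ is large. Rosay \cite{Ro} later extended these bundles to the disc. What remains of Serre's problem in this setting is to decide for which pairs $(f,m)$ the manifold $E_m(f)$ is Stein.

The answer is known for monomial maps. After the work of C\oe ur\'e--Loeb \cite{CL} and Oeljeklaus--Zaffran \cite{OZ}, Zaffran \cite{Za} proved that the bundle associated with $M\in\mathrm{GL}_d(\Z)$ is Stein if and only if $m\log\rho\le2\pi^2$, where $\rho$ is the larger of the spectral radii of $M$ and $M^{-1}$. In that case the compact torus acts on the fiber, so that one can expand functions in Laurent series. To our knowledge, no criterion has appeared even for general polynomial automorphisms of $\C^2$. In this paper we obtain one in terms of dynamical degrees.

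\subsection{The Stein criterion}\label{subsec:criterion}
Let $\lambda_0(f),\dots,\lambda_d(f)$ be the dynamical degrees of $f$ (see \S\ref{subsec:degrees}). On $\C^d$ one has $\lambda_1(f)=\lim_n\deg(f^n)^{1/n}$. Put
\[
\Lambda(f)=\max\bigl(\lambda_1(f),\lambda_1(f^{-1})\bigr).
\]
An \emph{invariant fibration} is a dominant rational map $q:X\dashrightarrow B$, with irreducible general fiber of positive dimension, such that $q\circ f=g\circ q$ for a birational self-map $g$ of $B$. We allow $B$ to be a point.

\begin{bigthm}\label{thm:criterion}
Suppose that one of the following conditions holds.
\begin{enumerate}
\item $\dim X\le2$, or $\lambda_1(f)=1$.
\item $\lambda_1(f)>\lambda_2(f)$, or $\lambda_1(f^{-1})>\lambda_2(f^{-1})$.
\item $f$ is a regular automorphism of $\C^d$ in the sense of Sibony \cite{Si}.
\item $f$ has an invariant fibration with two-dimensional fibers, and $\Lambda(g)<\Lambda(f)$.
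\end{enumerate}
Then $E_m(f)$ is Stein if and only if
\begin{equation}\label{eq:threshold}
m\log\Lambda(f)\le 2\pi^2 .
\end{equation}
\end{bigthm}

For a composition of H\'enon maps the criterion reads $m\log\deg f\le2\pi^2$. For the particular maps of \cite{De}, the negative half should be regarded as Demailly's. In dimension three, the theorem covers every automorphism with $\lambda_1(f)\ne\lambda_1(f^{-1})$ and every automorphism preserving a pencil of surfaces.

Theorem \ref{thm:criterion} is deduced from two more general statements. They involve the Lyapunov multipliers $\mu_k=\lambda_k/\lambda_{k-1}$ of \cite{Xi}, which form a non-increasing sequence with product $1$. The map $f$ is \emph{cohomologically hyperbolic} if none of them equals $1$.

\begin{bigthm}\label{thm:bounds}
Let $f$ be any algebraic automorphism of $X$.
\begin{enumerate}
\item If $m\log\Lambda(f)\le2\pi^2$, then $E_m(f)$ is Stein.
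\item If $\mu_p(f)>1>\mu_{p+1}(f)$ and $E_m(f)$ is Stein, then
\[
m\log\max\bigl(\mu_p(f),\mu_{p+1}(f)^{-1}\bigr)\le2\pi^2 .
\]
\end{enumerate}
\end{bigthm}

On the generic fiber of an invariant fibration, $f$ induces a twisted birational map $f_\eta$ in the sense of \cite{AX}. It has its own dynamical degrees and multipliers.

\begin{bigthm}\label{thm:liouville}
Let $q$ be an invariant fibration such that $m\,|\log\mu_k(f_\eta)|>2\pi^2$ for every $k$. Then every continuous plurisubharmonic function on $E_m(f)$, and hence every holomorphic function, is constant along the general fibers of $q$.
\end{bigthm}

We do not prove that \eqref{eq:threshold} is necessary for every $f$. The cases left open are described at the end of the paper.

\subsection{Holomorphic conjugacy}\label{subsec:conjugacy}
Cantat and Dujardin \cite{CD} proved that holomorphically conjugate H\'enon maps are polynomially conjugate, as conjectured in \cite{FM}. Buzzard and Forn\ae ss \cite{BF} showed that H\'enon maps do not embed in holomorphic flows. Since $E_m(f)$ depends only on the holomorphic conjugacy class of $f$, our results give information of this kind in every dimension.

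\begin{bigcor}\label{cor:conjugacy}
\leavevmode
\begin{enumerate}
\item Suppose that $f$ satisfies one of the conditions of Theorem \ref{thm:criterion} and is biholomorphically conjugate to an algebraic automorphism $f'$ of an affine variety. Then $\Lambda(f)\le\Lambda(f')$, with equality if $f'$ also satisfies one of these conditions.
\item If $f$ is cohomologically hyperbolic, or more generally if $f_\eta$ is so for some invariant fibration, then $f$ is not the time-one map of a holomorphic action of $\C$.
\end{enumerate}
\end{bigcor}

\begin{ex}
The maps $f_k(t,x,y)=(t+1,\,y,\,y^k-x)$, $k\ge2$, satisfy $\Lambda(f_k)=k$, so no two of them are holomorphically conjugate. This cannot be seen from topological entropy or periodic points. Indeed, H\'enon maps are isotopic to the identity, so every $f_k$ is smoothly conjugate to a translation of $\C^3$.
\end{ex}

The difficulty in proving that $E_m(f)$ is not Stein is that a plurisubharmonic exhaustion may grow arbitrarily fast, and at different rates in different directions. It therefore has no cohomology class on a compactification of the fiber. We record instead how deep its sublevel sets penetrate towards each divisor at infinity. After rescaling, the inverses of these depths are the coefficients of a nonzero effective divisor $\vartheta$, and the maximum principle shows that $\vartheta$ is nef on complete intersection surfaces. Harnack's inequality on the base limits the rate at which $f$ can expand or contract $\vartheta$. The Hodge index theorem forces one of these rates to be at least a Lyapunov multiplier.

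\subsection*{Organization of the paper}
Notation and known facts are collected in \S\ref{sec:definitions}, and exhaustion functions are constructed in \S\ref{sec:exhaustion}. The divisor $\vartheta$ is defined in \S\ref{sec:divisor} and compared with the dynamical degrees in \S\ref{sec:mixed}. The theorems are proved in \S\ref{sec:proofs}.

\section{Definitions}\label{sec:definitions}

\subsection{Suspensions}\label{subsec:suspensions}
Throughout the paper we put
\[
a=\frac{m}{4\pi},\qquad \Sigma=\{z\in\C:|\im z|<a\},\qquad \ell=\frac{\pi}{2a}=\frac{2\pi^2}{m}.
\]
Then $A_m\simeq\Sigma/\Z$, and $E_m(f)$ is the quotient of $\Sigma\times X$ by $(z,x)\mapsto(z+1,f(x))$. A function on $E_m(f)$ is thus a function $U$ on $\Sigma\times X$ with
\begin{equation}\label{eq:invariance}
U(z+1,f(x))=U(z,x).
\end{equation}
Condition \eqref{eq:threshold} means $\Lambda(f)\le e^\ell$. The map $z\mapsto-z$ identifies $E_m(f)$ with $E_m(f^{-1})$.

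\subsection{Models of a fibration}\label{subsec:models}
Fix an invariant fibration $q$ with fibers of dimension $s$. Let $Y\subset X\times B$ be the closure of its graph, and write $Y_O$ for the part of $Y$ above $O\subset B$. Functions on $X$ are also viewed as functions on $Y$. The morphism $Y\to B$ is affine. By Noether normalization, after replacing $B$ by a smooth affine open subset, there is a finite surjective morphism
\[
(q,\varpi):Y\longrightarrow B\times\C^s .
\]
We set $\varphi=\log^+\|\varpi\|$. If $B$ is a point, then $Y=X$ and $s=d$.

For $J=0,1,2,\dots$, resolution of singularities and generic smoothness provide a dense affine open set $B_J\subset B$ and a smooth projective morphism $Z_J\to B_J$ with connected fibers such that:
\begin{itemize}
\item for $|j|\le J$, the map $g^j$ is an open immersion of $B_J$ in $B$;
\item a dense open set $Z_J^\circ\subset Z_J$ has a proper birational morphism to $Y_{B_J}$, and the \emph{boundary} $Z_J\setminus Z_J^\circ$ is a relative simple normal crossing divisor;
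\item for $|j|\le J$, the map $\varpi\circ f^j$ extends to a morphism $Z_J\to\PP^s$;
\item $B_{J+1}\subset B_J$, and $Z_{J+1}\dashrightarrow Z_J$ is a morphism.
\end{itemize}
We call the $Z_J$ \emph{models}, and we replace $B$ by $B_0$. If $E$ is an irreducible component of the boundary, then $E^\circ$ is the complement in $E$ of the other components.

Let $H_j$ be the pullback of the hyperplane at infinity by $\varpi\circ f^j$. It is base point free, and big on the fibers of $Z_J\to B_J$. Its support is the whole boundary, because $(q,\varpi\circ f^j)$ is proper on $Z^\circ_J$. If $\tau$ is a local equation of $E$ at a point of $E^\circ$, then near that point
\begin{equation}\label{eq:local}
\varphi\circ f^j=-\ord_E(H_j)\log|\tau|+O(1).
\end{equation}
All intersection numbers below are computed on a fiber of $Z_J\to B_J$. They do not depend on the fiber.

\subsection{Dynamical degrees}\label{subsec:degrees}
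For $0\le k\le s$ and $n\geq0$, the positive integer
\[
\delta_k(n)=H_{j+n}^k\cdot H_j^{s-k}
\]
does not depend on $j$ or on the model. It is the $k$-th degree of $f_\eta^n$. We use the following facts in the form given by Abboud and Xie \cite[Theorems 1 and 2, \S\S2--3]{AX}. For relative dynamical degrees they go back to \cite{DN,Tr,Da}.

\begin{thm}\label{thm:known}
\leavevmode
\begin{enumerate}
\item There is $C_0>0$ such that $\delta_k(n+t)\le C_0\,\delta_k(n)\,\delta_k(t)$ for all $k,n,t$.
\item The limits $\lambda_k(f_\eta)=\lim_n\delta_k(n)^{1/n}$ exist and are log-concave in $k$. They are unchanged if $H_0$ is replaced by any big and nef divisor on a normal projective model of the generic fiber.
\item $\lambda_1(f)=\max\bigl(\lambda_1(f_\eta),\lambda_1(g)\bigr)$.
\end{enumerate}
\end{thm}

If $B$ is a point, then $f_\eta=f$, and we set $\lambda_1(g)=1$. The definition gives $\lambda_0(f_\eta)=\lambda_s(f_\eta)=1$ and $\lambda_k(f_\eta^{-1})=\lambda_{s-k}(f_\eta)$. Hence the multipliers of $f_\eta^{-1}$ are the inverses of those of $f_\eta$.

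\subsection{Plurisubharmonic functions}\label{subsec:psh}
We write psh for plurisubharmonic, and we allow the constant $-\infty$. A psh function which is bounded above on an irreducible quasi-projective variety is constant, since its pullback extends to a smooth compactification of a resolution. We need three further classical facts.

\begin{lemma}[Hartogs]\label{lem:hartogs}
Let $W$ be a complex manifold. Let $v(y,\zeta)$ be continuous on $W\times\{\re\zeta\ge0\}$, psh in the interior, and independent of $\im\zeta$. Suppose that $v(\cdot,0)<0$, and put
\[
h(y)=\inf\{r\ge0: v(y,r)\ge0\}\in(0,+\infty].
\]
Then $-h$ is psh.
\end{lemma}
\begin{proof}
We may assume that $W$ is a ball. Since $v$ is convex in $\re\zeta$, the pseudoconvex open set $\{\re\zeta>0,\ v<0\}$ equals $\{0<\re\zeta<h(y)\}$. Apply Kiselman's minimum principle \cite{Ki} to $-\re\zeta$ on this set.
\end{proof}

The second fact is the local maximum property of pseudoconcave sets (compare \cite{Sl}).

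\begin{lemma}\label{lem:levi}
On a complex surface, let $u$ be psh and let $w$ be smooth and strictly psh. Then the restriction of $w$ to $\{u\ge0\}$ has no local maximum.
\end{lemma}
\begin{proof}
Let $x$ be a local maximum. In coordinates $\xi$ centered at $x$ we have $w\ge w(x)+\re P(\xi)+c\|\xi\|^2$, where $c>0$ and $P$ is a holomorphic polynomial with $P(0)=0$. Take a small nonconstant analytic disc centered at $x$ in $\{P=0\}$. Away from the center we have $w>w(x)$, hence $u<0$. The submean inequality gives $u(x)<0$, a contradiction.
\end{proof}

\begin{lemma}[Harnack]\label{lem:harnack}
Let $a'>0$ and $\ell'=\pi/(2a')$. Let $D$ be a compact horizontal segment of positive length in the strip $\{|\im z|<a'\}$. There is $C>0$ with the following property. For every $j\in\Z$, if $L$ is large enough, every positive superharmonic function $\rho$ on the rectangle $\{|\re z|<L,\ |\im z|<a'\}$ satisfies
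\[
\min_{D+j}\rho\ \ge\ C^{-1}e^{-\ell'|j|}\min_D\rho .
\]
\end{lemma}
\begin{proof}
Let $\omega_L$ be the continuous function on the closed rectangle which is $1$ on $D$, is $0$ on the sides, and is harmonic elsewhere. The minimum principle gives $\rho\ge\omega_L\min_D\rho$. As $L\to\infty$, the functions $\omega_L$ increase to a positive superharmonic function $\omega$ on the strip.

The map $\zeta=\tanh(\ell'z/2)$ identifies the strip with the unit disc. On the disc, a positive superharmonic function dominates a positive multiple of $1-|\zeta|$. Thus $\omega>C^{-1}e^{-\ell'|j|}$ on $D+j$, with $C$ independent of $j$. By compactness of $D+j$, the same holds for $\omega_L$ when $L$ is large.
\end{proof}

\section{Construction of exhaustion functions}\label{sec:exhaustion}

As in \cite{Za}, we sum over the deck group with weights of doubly exponential decay. Embed $X$ as a closed subvariety of an affine space and put $\psi(x)=\log(e+\|x\|^2)$.

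\begin{lemma}\label{lem:growth}
Suppose that $\Lambda(f)\le e^\ell$. For every $\eps>0$ there is $C_\eps\ge1$ such that $\psi\circ f^n\le C_\eps e^{(\ell+\eps)|n|}\psi$ for all $n\in\Z$.
\end{lemma}
\begin{proof}
By symmetry we may assume $n\ge0$. Let $\overline X$ be the normalization of the projective closure of $X$, let $L$ be the pullback of the hyperplane at infinity, and put $d_n=(f^n)^*L\cdot L^{d-1}$. Every prime divisor at infinity has $L$-degree at least one, so the coordinates of $f^n$ have poles of order at most $d_n$ along it. They are therefore sections of $d_nL$, and $\psi\circ f^n\le d_n\psi+O_n(1)$.

Since $d_n^{1/n}\to\lambda_1(f)$, there is $n_0\geq1$ with $d_{n_0}\le K:=e^{(\ell+\eps)n_0}$. As $K>1$, a large constant $C$ satisfies $(\psi+C)\circ f^{n_0}\le K(\psi+C)$. The lemma follows by iteration, because $\psi\ge1$.
\end{proof}

The next lemma is designed to include the case of equality in \eqref{eq:threshold}.

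\begin{lemma}\label{lem:weight}
Put $D_n=\inf_{0<\eps\le1}C_\eps e^{(\ell+\eps)|n|}$. There is an entire function $F$ such that $\re F(z+n)/D_n\to+\infty$ as $|n|\to\infty$, locally uniformly for $z\in\Sigma$.
\end{lemma}
\begin{proof}
Consider the even function
\[
\chi(t)=\log(1+|t|)+\inf_{0<\eps\le1}\bigl(\log C_\eps+\eps|t|\bigr),\qquad t\in\R .
\]
It is Lipschitz. On $[0,\infty)$ it is increasing, concave and $o(t)$, so $\chi'(t)\to0$ as $|t|\to\infty$. Put
\[
G(z)=\pi^{-1/2}\int_\R\chi(t)e^{-(z-t)^2}\,dt .
\]
This function is entire and real on $\R$, and $G-\chi$ is bounded on $\R$. By dominated convergence, $G'(z)\to0$ as $|\re z|\to\infty$, uniformly in $\Sigma$. Hence $\re G(z)=\chi(\re z)+O(1)$ and $\im G(z)\to0$.

Take $F(z)=e^{G(z)}\cosh(\ell z)$. If $|\im z|\le a'<a$, then $|\arg F(z)|\le\ell a'+o(1)$ as $|\re z|\to\infty$, and $\ell a'<\pi/2$. So for $z$ in a compact subset of $\Sigma$ and $|n|$ large,
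\[
\re F(z+n)\ge c\,e^{\ell|n|+\chi(n)}=c\,(1+|n|)D_n
\]
for some $c>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounds}(1)]
By the two lemmas, and since $D_n\geq e^{\ell|n|}$, the series
\[
U(z,x)=\sum_{n\in\Z}\bigl|e^{-F(z+n)}\bigr|^2\bigl(e+\|f^n(x)\|^2\bigr)
\]
converges locally uniformly on $\Sigma\times X$. It is a sum of squared moduli of holomorphic functions, so it is smooth and psh. It satisfies \eqref{eq:invariance}. The term $n=0$ shows that $U$ is strictly psh on the fibers of $E_m(f)$ and proper above compact subsets of $A_m$. Adding a strictly subharmonic exhaustion of $A_m$ gives a strictly psh exhaustion of $E_m(f)$. This manifold is therefore Stein, by Grauert's theorem \cite{Gr}.
\end{proof}

\section{A divisor at infinity}\label{sec:divisor}

We keep the notation of \S\ref{subsec:models} and assume $s\ge2$.

\begin{dfn}\label{dfn:controlled}
Let $(c_j)_{j\in\Z}$ be positive numbers. A sequence $(u_N)$ of continuous psh functions on $X$ is \emph{controlled by $(c_j)$} if there are numbers $R_N\to\infty$ and a nonempty open set $O\Subset B$ such that:
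\begin{enumerate}
\item[(C1)] every compact subset of $X$ lies in $\{u_N<0\}$ for large $N$;
\item[(C2)] for large $N$, some point of $Y_{\overline O}$ satisfies $u_N\ge0$ and $\varphi\le R_N$;
\item[(C3)] for every $j$, we have $u_N\circ f^{-j}<0$ on $Y_O\cap\{\varphi<R_N/c_j\}$ for large $N$.
\end{enumerate}
\end{dfn}

We fix such a sequence. No growth condition is imposed on the $u_N$.

\subsection{Depth along a boundary component}
Let $E$ be a boundary component of a model $Z=Z_J$. Let $y\in E^\circ$ and let $\tau$ be a local equation of $E$ at $y$. We define
\begin{equation}\label{eq:depth}
h(y)=\inf\ \liminf_{i\to\infty}\frac{-\log|\tau(x_i)|}{R_{N_i}}\ \in[0,+\infty],
\end{equation}
where the infimum is over all sequences $N_i\to\infty$ and $x_i\to y$ with $x_i\in Z^\circ$ and $u_{N_i}(x_i)\ge0$. It is $+\infty$ if there is no such sequence. It does not depend on $\tau$, and when it is finite a diagonal argument shows that it is attained.

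The following lemma plays the role that Lelong's theorem on fiberwise growth plays in \cite{Sk,De}.

\begin{lemma}\label{lem:constant}
The function $h$ is constant on $E^\circ$.
\end{lemma}
\begin{proof}
Take coordinates $(\tau,\xi)$ near a point of $E^\circ$. After rescaling, they are defined on a neighborhood of $\{|\tau|\le1\}\times\overline W$, where $W$ is a ball, and the boundary is $\{\tau=0\}$ there. Put
\[
h_N(\xi)=\inf\bigl\{-\log|\tau| : 0<|\tau|\le1,\ u_N(\tau,\xi)\ge0\bigr\}.
\]
By (C1), $h_N\to+\infty$ uniformly. For large $N$ the function $-h_N$ is psh, by Lemma \ref{lem:hartogs} applied to $v(\xi,\zeta)=\max_{|\tau|=e^{-\re\zeta}}u_N(\tau,\xi)$. Moreover
\[
-h(\xi)=\limsup_{N\to\infty,\ \xi'\to\xi}\frac{-h_N(\xi')}{R_N}=\lim_{N_0\to\infty}\Bigl(\sup_{N\ge N_0}\frac{-h_N}{R_N}\Bigr)^{*}(\xi),
\]
where the star is upper semicontinuous regularization. So $-h$ is locally a decreasing limit of nonpositive psh functions. It is thus psh and bounded above on the irreducible quasi-projective variety $E^\circ$, hence constant.
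\end{proof}

Let $h_E$ be this constant. We define
\[
\vartheta=\sum_E\vartheta_E\,E,\qquad \vartheta_E=1/h_E .
\]
A morphism of models is an isomorphism above the general point of $E$, so $h_E$ does not change when $E$ is replaced by its strict transform. The divisors $\vartheta$ on the various models are therefore compatible under pushforward. By the projection formula, the numbers $\vartheta\cdot H_{j_1}\cdots H_{j_{s-1}}$ do not depend on the model. One may view $\vartheta$ as a substitute, for functions of arbitrary growth, for the valuative transform of \cite{BFJ}.

\begin{prop}\label{prop:size}
On $Z_J$ we have $0\le\vartheta\le c_jH_j$ for $|j|\le J$, and $\vartheta\ne0$.
\end{prop}
\begin{proof}
Since $g$ is birational, we can choose $y\in E^\circ$ above a point $b\in B_J$ with $g^j(b)\in O$. For a sequence as in \eqref{eq:depth}, condition (C3) gives $\varphi(f^j(x_i))\ge R_{N_i}/c_j$ for large $i$. By \eqref{eq:local} we get $\ord_E(H_j)\,h_E\ge1/c_j$. This is the first assertion. In particular the coefficients of $\vartheta$ are finite.

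It suffices to prove the second assertion on $Z_0$. Lift the points of (C2) to points $x_N\in Z_0^\circ$. A subsequence converges in $Z_0$, and by (C1) its limit lies in the boundary. Take coordinates $(\tau_1,\dots,\tau_k,\xi)$ centered at the limit, defined near the closed unit polydisc, in which the boundary is $\{\tau_1\cdots\tau_k=0\}$. Since $H_0$ contains every boundary component,
\[
t_N:=-\log|\tau_1\cdots\tau_k|(x_N)\le\varphi(x_N)+O(1)\le R_N+O(1).
\]
The function
\[
(\alpha_1,\dots,\alpha_k)\longmapsto\max\bigl\{u_N(\tau_1,\dots,\tau_k,\xi(x_N)) : |\tau_i|=e^{-\alpha_i}\bigr\}
\]
is convex. It is nonnegative at a point of the simplex $\{\alpha_i\ge0,\ \sum\alpha_i=t_N\}$, hence at a vertex. So $u_N\ge0$ at a point where one $\tau_i$ has modulus $e^{-t_N}$ and the others have modulus $1$. A subsequence of these points converges to a point of some $E^\circ$, and $h_E\le1$.
\end{proof}

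\subsection{Positivity on surfaces}
A divisor on a model $Z$ will be called \emph{free} if it is the pullback of a hyperplane by a morphism to a projective space which is generically finite on the fibers of $Z\to B_J$. The $H_j$ are free. So are relatively very ample divisors, because $B_J$ is affine.

Let $L_1,\dots,L_{s-2}$ be free. Intersecting a fiber with the pullbacks of general hyperplanes, we obtain by Bertini's theorems a smooth connected projective surface $S$, transverse to all strata of the boundary. We say that $S$ is a surface \emph{of class} $L_1\cdots L_{s-2}$. If $s=2$, it is just a fiber.

\begin{prop}\label{prop:nef}
The restriction of $\vartheta$ to such a surface $S$ is nef.
\end{prop}
\begin{proof}
Suppose not. Since $\vartheta|_S$ is effective, there are a boundary component $E$ with $\vartheta_E>0$ and a connected component $\Gamma$ of the smooth curve $E\cap S$ such that $\vartheta\cdot\Gamma<0$. Choose numbers $b_{E'}$, one for each boundary component $E'$, with
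\begin{equation}\label{eq:perturb}
b_E=\vartheta_E,\qquad b_{E'}>\vartheta_{E'}\ \text{ for }E'\ne E,\qquad \sum_{E'}b_{E'}\,(E'\cdot\Gamma)<0 .
\end{equation}

\emph{A test function.} Let $\sigma_{E'}$ be the canonical section of $\mathcal O_Z(E')$, and choose smooth metrics on these line bundles. For a smooth function $\chi$ on $Z$ and a constant $K>0$, put
\[
w=\sum_{E'}b_{E'}\log\|\sigma_{E'}\|+\chi+K\|\sigma_E\|^2 .
\]
The function $w$ tends to $-\infty$ at the boundary, and the form $dd^cw$ on $Z^\circ$ extends to a smooth form $\Theta$ on $Z$.

By \eqref{eq:perturb} we have $\int_\Gamma\Theta>0$, so we can choose $\chi$ such that $\Theta|_\Gamma>0$. Along $\Gamma$, the form $dd^c\|\sigma_E\|^2$ is semipositive on $TS$ with kernel $T\Gamma$. Hence for large $K$ the form $\Theta$ is positive definite on $TS$ along $\Gamma$. Fix a compact neighborhood $V$ of $\Gamma$ in $Z$ so small that:
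\begin{itemize}
\item $\Theta$ is positive definite on $TS$ at every point of $S\cap V$;
\item $S\cap\partial V$ contains no point of $E$, and no point lying on two boundary components.
\end{itemize}

\emph{The maximum principle.} Choose $y\in\Gamma\cap E^\circ$ and a sequence $(N_i,x_i)$ realizing $h(y)=h_E$ as a limit. Then
\[
-w(x_i)/R_{N_i}\longrightarrow b_Eh_E=1 .
\]
Moving slightly the fiber and the hyperplanes that define $S$, we obtain smooth surfaces $S_i\ni x_i$ converging smoothly to $S$. For large $i$, the function $w$ is strictly psh on $S_i$ at all points of $S_i\cap V\cap Z^\circ$. It attains its maximum on the nonempty set
\[
S_i\cap V\cap Z^\circ\cap\{u_{N_i}\ge0\}
\]
at some point $x_i'$, and $x_i'\in\partial V$ by Lemma \ref{lem:levi}.

A subsequence of $(x'_i)$ converges to a point $y'\in S\cap\partial V$. By (C1), $y'$ lies in the boundary of $Z$. By the choice of $V$, it lies in $E'^\circ$ for some $E'\ne E$. As $w(x'_i)\ge w(x_i)$, we get
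\[
b_{E'}h_{E'}\le\liminf_i\frac{-w(x_i')}{R_{N_i}}\le1 .
\]
This says that $b_{E'}\le\vartheta_{E'}$, contrary to \eqref{eq:perturb}.
\end{proof}

\section{Mixed degrees}\label{sec:mixed}

\subsection{An inequality on surfaces}
We use the Hodge index theorem in the form of a Ptolemy inequality. Inequalities of this type are applied to degree growth in \cite{Hu}.

\begin{lemma}\label{lem:ptolemy}
Nef classes $\alpha_1,\dots,\alpha_4$ on a smooth connected projective surface satisfy
\[
(\alpha_1\cdot\alpha_2)(\alpha_3\cdot\alpha_4)\le2(\alpha_1\cdot\alpha_3)(\alpha_2\cdot\alpha_4)+2(\alpha_1\cdot\alpha_4)(\alpha_2\cdot\alpha_3).
\]
\end{lemma}
\begin{proof}
This is clear if the Picard number is one. Otherwise, by the Hodge index theorem, there are coordinates in which the intersection form is $tt'-\langle\xi,\xi'\rangle$ and every nef class is a nonnegative combination of vectors $(1,\xi)$ with $\|\xi\|=1$. By multilinearity we may assume that $\alpha_i=(1,\xi_i)$ is of this form. Then $\alpha_i\cdot\alpha_j=\frac12\|\xi_i-\xi_j\|^2$, and the result follows by squaring Ptolemy's inequality for the four points $\xi_i$.
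\end{proof}

\begin{cor}\label{cor:positive}
We have $\vartheta\cdot H_0^{s-1}>0$.
\end{cor}
\begin{proof}
Let $L$ be relatively very ample on $Z_0$. Then $\vartheta\cdot L^{s-1}>0$ by Proposition \ref{prop:size}. For $1\le k\le s-1$, apply Lemma \ref{lem:ptolemy} to $(\vartheta,L,H_0,H_0)$ on a surface of class $L^{k-1}H_0^{s-1-k}$, which is allowed by Proposition \ref{prop:nef}. We find that $\vartheta\cdot L^kH_0^{s-1-k}>0$ implies $\vartheta\cdot L^{k-1}H_0^{s-k}>0$.
\end{proof}

\subsection{Comparison with the multipliers}
For $0\le k\le s-1$ and $n\ge1$, put
\[
\gamma_k(n)=\frac{\vartheta\cdot H_n^k\cdot H_0^{s-1-k}}{\delta_k(n)} .
\]
By Corollary \ref{cor:positive}, $\gamma_0$ is a positive constant. By Proposition \ref{prop:size},
\begin{equation}\label{eq:gamma}
0\le\gamma_k(n)\le c_0,\qquad \gamma_k(n)\le c_n\,\frac{\delta_{k+1}(n)}{\delta_k(n)} .
\end{equation}
The next estimate is in the spirit of the recursive inequalities of \cite{Xi}, with one factor replaced by $\vartheta$.

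\begin{lemma}\label{lem:recursion}
For every integer $t\ge1$ there is $K_t>0$ such that, for $1\le k\le s-1$ and all $n\ge1$,
\begin{equation}\label{eq:recursion}
\gamma_{k-1}(n)\le 2^sc_{-t}\,\frac{\delta_k(n)}{\delta_k(n+t)}\,\frac{\delta_{k-1}(n+t)}{\delta_{k-1}(n)}+K_t\,\gamma_k(n).
\end{equation}
\end{lemma}
\begin{proof}
Write $P=H_n$, $H=H_0$ and $Q=H_{-t}$. The symbol $\lesssim$ denotes an inequality up to a constant depending on $t$ but not on $n$.

On $Z_t$ the divisors $Q$ and $H$ have the same support, so each is at most a multiple of the other. In an intersection of $s$ divisors chosen among $P,H,Q$, replacing one factor $Q$ by $H$ thus changes the result by a bounded factor. The same holds when one of the factors is $\vartheta$. Indeed, on the surface cut out by the remaining $s-2$ factors, $\vartheta$ is nef and effective boundary divisors restrict to effective divisors.

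For $0\le i\le s-k$, put
\[
x_i=\vartheta\cdot P^{k-1}Q^iH^{s-k-i},\qquad y_i=P^kQ^iH^{s-k-i}>0 .
\]
For $i<s-k$, apply Lemma \ref{lem:ptolemy} to $(\vartheta,H,P,Q)$ on a surface of class $P^{k-1}Q^iH^{s-1-k-i}$. This gives
\[
x_i\,y_{i+1}\le2\,x_{i+1}\,y_i+2\,\bigl(\vartheta\cdot P^kQ^iH^{s-1-k-i}\bigr)\bigl(P^{k-1}Q^{i+1}H^{s-k-i}\bigr).
\]
The last term is $\lesssim\gamma_k(n)\delta_k(n)\delta_{k-1}(n)$, and $\delta_k(n)\lesssim y_i$ for every $i$. Therefore
\[
\frac{x_i}{y_i}-2\,\frac{x_{i+1}}{y_{i+1}}\lesssim\gamma_k(n)\frac{\delta_{k-1}(n)}{\delta_k(n)},
\qquad\text{whence}\qquad
\frac{x_0}{y_0}-2^{s-k}\,\frac{x_{s-k}}{y_{s-k}}\lesssim\gamma_k(n)\frac{\delta_{k-1}(n)}{\delta_k(n)} .
\]
Now $x_0=\gamma_{k-1}(n)\delta_{k-1}(n)$, $y_0=\delta_k(n)$ and $y_{s-k}=\delta_k(n+t)$. Since $\vartheta\le c_{-t}Q$, we also have $x_{s-k}\le c_{-t}\,\delta_{k-1}(n+t)$. Multiplying by $\delta_k(n)/\delta_{k-1}(n)$ gives \eqref{eq:recursion}.
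\end{proof}

\begin{thm}\label{thm:dichotomy}
Suppose that there is a sequence of psh functions controlled by $(c_j)$. Then for $1\le p\le s-1$,
\[
\limsup_{n\to\infty}c_{-n}^{1/n}\ge\mu_p(f_\eta)\qquad\text{or}\qquad\limsup_{n\to\infty}c_n^{1/n}\ge\mu_{p+1}(f_\eta)^{-1}.
\]
\end{thm}
\begin{proof}
Suppose that both inequalities fail. We show by descending induction on $k\le p$ that the Ces\`aro means of $\gamma_k(n)$ tend to $0$. For $k=0$ this contradicts Corollary \ref{cor:positive}.

For $k=p$, the failure of the second inequality and \eqref{eq:gamma} give $\gamma_p(n)\to0$.

Assume the assertion for some $k$ with $1\le k\le p$. Since the first inequality fails and $\mu_k\ge\mu_p$, there is $\eps>0$ such that $c_{-t}\le e^{-3\eps t}\mu_k^t$ for large $t$. For fixed $t$, consider the sequence
\[
\Delta_t(n)=\log\frac{C_0\,\delta_k(t)\,\delta_k(n)}{\delta_k(n+t)} .
\]
It is nonnegative by Theorem \ref{thm:known}. Its Ces\`aro means telescope, and converge to $\log(C_0\delta_k(t))-t\log\lambda_k(f_\eta)$, which is $o(t)$. Hence the upper density $\kappa_t$ of the set $\{n:\Delta_t(n)>\eps t\}$ tends to $0$ as $t\to\infty$.

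If $t$ is large and $n$ is outside this set, then
\[
\frac{\delta_k(n)}{\delta_k(n+t)}\,\frac{\delta_{k-1}(n+t)}{\delta_{k-1}(n)}\le\frac{e^{\eps t}}{C_0\,\delta_k(t)}\,C_0\,\delta_{k-1}(t)\le e^{2\eps t}\mu_k^{-t},
\]
so that $\gamma_{k-1}(n)\le2^se^{-\eps t}+K_t\gamma_k(n)$ by Lemma \ref{lem:recursion}. For the other $n$ we have $\gamma_{k-1}(n)\le c_0$. By the induction hypothesis, the upper limit of the Ces\`aro means of $\gamma_{k-1}$ is at most $2^se^{-\eps t}+c_0\kappa_t$. Letting $t\to\infty$ completes the induction.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{The inner radius}\label{subsec:radius}
Let $U$ be a continuous psh function on $\Sigma\times X$ satisfying \eqref{eq:invariance}, and let $O\Subset B$ be a nonempty open set. Put
\[
M(z,r)=\max\bigl\{U(z,x):x\in Y_{\overline O},\ \|\varpi(x)\|\le e^r\bigr\}.
\]
The function $M(z,\re\zeta)$ is continuous and psh on $\Sigma\times\C$. Indeed, $(q,\varpi)$ is finite and open, so the maximum $\widetilde U(z,b,\xi)$ of $U(z,\cdot)$ on its fiber above $(b,\xi)$ is continuous. It is psh off the branch locus, hence everywhere. Finally, $M(z,\re\zeta)$ is the maximum of $\widetilde U(z,b,e^\zeta\xi)$ over $b\in\overline O$ and $\|\xi\|\le1$.

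For a level $T\in\R$, define the \emph{inner radius}
\[
\rho_T(z)=\inf\{r\ge0:M(z,r)\ge T\}\in[0,+\infty].
\]
It is lower semicontinuous, and superharmonic on $\{\rho_T>0\}$ by Lemma \ref{lem:hartogs}. It tends to $+\infty$ locally uniformly as $T\to\infty$. Given a compact horizontal segment $D\subset\Sigma$, we put
\[
r_j(T)=\min_{D+j}\rho_T,\qquad v_j=\max_{z\in D+j}U(z,\cdot)\qquad(j\in\Z).
\]
The $v_j$ are continuous psh functions on $X$, and $v_i\circ f^{-j}=v_{i+j}$ by \eqref{eq:invariance}. By construction:
\begin{enumerate}
\item[(R1)] $v_i\circ f^{-j}<T$ on $Y_{\overline O}\cap\{\varphi<r_{i+j}(T)\}$;
\item[(R2)] if $r_i(T)<\infty$, some point of $Y_{\overline O}$ satisfies $v_i\ge T$ and $\varphi\le r_i(T)$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:liouville}]
The multipliers of $f_\eta$ have product $1$ and avoid $[e^{-\ell},e^\ell]$. So there is $p$ with $1\le p\le s-1$ such that $\mu_p>e^\ell$ and $\mu_{p+1}^{-1}>e^{\ell}$.

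Shrink $B$ as in \S\ref{subsec:models}, and suppose that $U(z_0,\cdot)$ is not constant on some fiber $Y_b$. Choose $a'$ with $|\im z_0|<a'<a$, so close to $a$ that both inequalities still hold with $\ell'=\pi/(2a')$ in place of $\ell$. Choose $O\ni b$ and a segment $D\ni z_0$ of positive length.

The fiber $Y_b$ is irreducible, so $U(z_0,\cdot)$ is not bounded above on it. Thus $r_0(T)<\infty$ for every $T$. Put $u_N=v_0-N$ and $R_N=r_0(N)$. Condition (C1) is clear, and (C2) is (R2). By Lemma \ref{lem:harnack}, for each $j$ we have $r_j(N)\ge C^{-1}e^{-\ell'|j|}R_N$ for large $N$. By (R1), the sequence $(u_N)$ is controlled by $c_j=Ce^{\ell'|j|}$. This contradicts Theorem \ref{thm:dichotomy}.
\end{proof}

\subsection{Moving along the strip}\label{subsec:moving}
Theorem \ref{thm:liouville} bounds the smaller of $\mu_p$ and $\mu_{p+1}^{-1}$. To bound the larger, we move along $\Sigma$ to a place where the inner radius does not decay quickly to the right. We must do so while keeping it positive on a wide rectangle.

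In this subsection $B$ is a point, $U$ comes from a psh exhaustion of $E_m(f)$, and $D=[-2,2]$. All inner radii are then finite. We write $z=\mathsf x+i\mathsf y$ for points of $\Sigma$.

\begin{lemma}\label{lem:selection}
Let $0<a'<a$, $\eps>0$ and $N\ge2$. There are a level $T$ and an integer $j_0$ such that:
\begin{enumerate}
\item $\rho_T\ge N$ on the rectangle $\{|\mathsf x-j_0|\le N,\ |\mathsf y|\le a'\}$;
\item $r_{j_0+n}(T)\ge e^{-\eps n}r_{j_0}(T)$ for $0\le n\le N$.
\end{enumerate}
\end{lemma}
\begin{proof}
We omit $T$ from the notation. Since $\varpi$ is finite, there is $\beta\ge1$ with $\varphi\circ f^{\pm1}\le\beta(\varphi+1)$. By \eqref{eq:invariance},
\begin{equation}\label{eq:step}
\rho(z\pm1)\ge\rho(z)/\beta-1 .
\end{equation}
So there is $R>0$, independent of $T$, such that $\rho(z)\ge R$ implies $\rho(z+n)\ge N$ for all integers $|n|\le N$. Call a pair $(j,\sigma)$, with $0<\sigma<a$, \emph{thick} if $\rho\ge R$ on $\{|\mathsf x-j|\le1,\ |\mathsf y|\le\sigma\}$. If $(j_0,a')$ is thick, then (1) holds.

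\emph{Step 1: thickness propagates.} Suppose that $(j,\sigma)$ is thick. On the two rectangles $\{|\mathsf x-j|\le2,\ 0\le\pm\mathsf y\le\sigma\}$, the function $\rho$ is positive and superharmonic, and it is at least $r_j$ on their common side. The minimum principle gives
\[
\rho(z)\ge r_j\,\cos\frac{\pi(\mathsf x-j)}4\ \frac{\sinh\bigl(\pi(\sigma-|\mathsf y|)/4\bigr)}{\sinh(\pi a/4)} .
\]
Thus $\rho\ge c\,r_j(\sigma-|\mathsf y|)$ for $|\mathsf x-j|\le1$ and $|\mathsf y|\le\sigma$, where $c>0$ depends only on $a$. Put $C_1=\beta(R+1)/c$. By \eqref{eq:step}, the pair $(j-1,\sigma-C_1/r_j)$ is thick, provided that $\sigma>C_1/r_j$.

\emph{Step 2: choice of $T$ and $j_0$.} Fix $a''\in(a',a)$ and put $r_*=\min_{-N\le j\le0}r_j$. Take $T$ so large that $(0,a'')$ is thick and
\begin{equation}\label{eq:width}
\frac{C_1}{r_*}\sum_{n\ge0}e^{-\eps(n-N)}<a''-a' .
\end{equation}
Let $j_0$ be the largest integer $\le-N$ satisfying (2), or $-\infty$ if there is none. Then
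\begin{equation}\label{eq:exponential}
r_j\ge e^{\eps(|j|-N)}r_*\qquad\text{for }j_0<j\le0 .
\end{equation}
This is clear for $j\ge-N$. For $j_0<j<-N$ there is $1\le n\le N$ with $r_j>e^{\eps n}r_{j+n}$, so it follows by descending induction. By Step 1, \eqref{eq:width} and \eqref{eq:exponential}, the pair $(j,a')$ is thick for all integers $j$ with $j_0\le j\le0$. It remains to exclude $j_0=-\infty$.

\emph{Step 3: $j_0$ is finite.} Otherwise $r_{-n}$ grows at least exponentially in $n$. Since $U(-n,x)=U(0,f^n(x))$, the map $f^n$ sends $\{\varphi<r_{-n}\}$ into the compact set $K=\{U(0,\cdot)\le T\}$.

Embed $X$ in an affine space, let $P$ be a coordinate function, and let $\nu=\deg\varpi$. The characteristic polynomial of $P\circ f^n$ with respect to $\varpi$ is monic of degree $\nu$. Its coefficients are holomorphic, and bounded uniformly in $n$, on the ball of radius $e^{r_{-n}}$ in $\C^d$.

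Let $V\subset X$ be a compact connected set with more than one point. By the Schwarz lemma, on $\varpi(V)$ these coefficients differ from their values at $0$ by $O(e^{-r_{-n}})$. So every value of $P\circ f^n$ on $V$ is within $O(e^{-r_{-n}/\nu})$ of one of $\nu$ complex numbers. As $V$ is connected,
\[
\diam f^n(V)=O(e^{-r_{-n}/\nu}).
\]
On the other hand, $f^n(V)\subset K$ for large $n$, and $f^{-1}$ is Lipschitz on $K$. Hence $\diam f^n(V)\ge e^{-O(n)}$. We get $r_{-n}=O(n)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounds}(2)]
Fix $0<a'<a$, put $\ell'=\pi/(2a')$, and choose $\eps>0$ with $e^\eps<\mu_{p+1}^{-1}$. For each $N$, take $T$ and $j_0$ from Lemma \ref{lem:selection} and put
\[
u_N=v_{j_0}-T,\qquad R_N=r_{j_0}(T)\ge N .
\]
By (R1), $u_N<0$ on $\{\varphi<R_N\}$. This gives (C1), since $\varphi$ is an exhaustion of $X$. Condition (C2) is (R2). Using (R1) again, we obtain (C3) with $c_n=e^{\eps n}$ for $n\ge0$ from Lemma \ref{lem:selection}(2), and with $c_{-n}=Ce^{\ell'n}$ for $n>0$ from Lemmas \ref{lem:selection}(1) and \ref{lem:harnack}.

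The second alternative of Theorem \ref{thm:dichotomy} is excluded by the choice of $\eps$. Hence $\mu_p\le e^{\ell'}$, and letting $a'\to a$ gives $\mu_p\le e^\ell$. Applying this to $f^{-1}$ gives $\mu_{p+1}^{-1}\le e^\ell$.
\end{proof}

\subsection{The criterion and its consequences}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Sufficiency is Theorem \ref{thm:bounds}(1). Suppose that $E_m(f)$ is Stein.

In case (2) we may assume $\lambda_1(f)>\lambda_2(f)$. Then $\mu_1>1>\mu_2$, so $\lambda_1(f^{-1})=\lambda_{d-1}(f)\le\lambda_1(f)$. Thus $\Lambda(f)=\mu_1$, and Theorem \ref{thm:bounds}(2) gives \eqref{eq:threshold}.

In case (1), if $\lambda_1(f)=1$, then all the multipliers equal $1$ and there is nothing to prove. Otherwise $d=2$ and $\lambda_1(f)>1=\lambda_2(f)$, which is case (2).

In case (3), put $d_\pm=\deg f^{\pm1}\geq2$. There is $p$ such that $\lambda_k(f)=d_+^k$ for $k\le p$ and $\lambda_k(f)=d_-^{d-k}$ for $k\ge p$, see \cite[\S2]{Si}. So $\Lambda(f)=\max(\mu_p,\mu_{p+1}^{-1})$, and Theorem \ref{thm:bounds}(2) applies.

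In case (4) we have $s=2$, so $f_\eta$ and $f_\eta^{-1}$ have the same first dynamical degree $\lambda$. Theorem \ref{thm:known}(3), applied to $f^{\pm1}$, gives $\Lambda(f)=\max(\lambda,\Lambda(g))$. Hence $\Lambda(f)=\lambda$. The multipliers of $f_\eta$ are $\lambda$ and $\lambda^{-1}$. If $m\log\lambda>2\pi^2$, then Theorem \ref{thm:liouville} shows that holomorphic functions do not separate the points of $E_m(f)$, which is absurd.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conjugacy}]
A conjugacy identifies $E_m(f)$ with $E_m(f')$ for all $m$. By Theorems \ref{thm:bounds}(1) and \ref{thm:criterion}, the inequality $m\log\Lambda(f')\le2\pi^2$ then implies $m\log\Lambda(f)\le2\pi^2$. This proves (1).

If $f=\phi_1$ for a holomorphic action $(\phi_z)_{z\in\C}$, then $(z,x)\mapsto(z,\phi_{-z}(x))$ identifies $E_m(f)$ with the Stein manifold $A_m\times X$. For large $m$ this contradicts Theorem \ref{thm:liouville}, which proves (2).
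\end{proof}

\begin{rmk}
The number $\ell$ is the length of the closed geodesic of $A_m$ for the complete metric of curvature $-1$. Consider a flat bundle over any hyperbolic Riemann surface, with fiber an affine surface and algebraic monodromy. Coverings of Stein manifolds are Stein. So if the total space is Stein, the monodromy $f$ along a closed geodesic of length $\ell$ satisfies $\log\lambda_1(f)\le\ell$.
\end{rmk}

Two situations are not covered by Theorem \ref{thm:criterion}. For a cohomologically hyperbolic map in dimension at least four, the two bounds of Theorem \ref{thm:bounds} may differ. For a map with $\lambda_1>1$ and a multiplier equal to $1$, we obtain an obstruction only from an invariant fibration. In both situations the reason is that $\vartheta$ only detects the directions in which the sublevel sets are shortest. By \cite{Za}, condition \eqref{eq:threshold} is still the right one for monomial maps, and it is natural to ask whether it is so for every automorphism.

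\end{document}
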